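\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Ot}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\vp}{\varphi}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\st}{\operatorname{st}}

\title{Ricci Flow and the Continuum Limit of Nonlinear Sigma Models\\ with Symmetric and Isotropy Irreducible Targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-dimensional nonlinear Sigma models are constructed, outside perturbation theory, for every closed isotropy irreducible target of positive Ricci curvature. This covers all irreducible symmetric spaces of compact type, hence the $\mathbb{CP}^N$, Grassmannian and principal chiral models. We control an exact block spin transformation, large fields included, from an arbitrarily weak bare coupling up to a fixed one, and we show that the effective target metric follows the Ricci flow. As a consequence the nearest neighbour lattice models have subsequential continuum and infinite volume limits. Each limit is a non-Gaussian, Euclidean invariant, reflection positive field theory, whose short distance behaviour is given by the heat equation along the ancient Ricci flow of the target.
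\end{abstract}

\section{Introduction}

The Ricci flow was found twice, by Hamilton \cite{Ham} as a geometric evolution equation and by Friedan \cite{Fri} as the one-loop renormalization group equation of the two-dimensional nonlinear Sigma model. An Einstein manifold of positive curvature shrinks under the flow, so it becomes large and almost flat in the remote past. In field theory this is asymptotic freedom, predicted for spheres by Polyakov \cite{Pol}, see also \cite{BZ}. It is the reason why such a target is expected to define a quantum field theory without cutoff.

Carfora, Dappiaggi, Drago and Rinaldi \cite{CDDR} derived the flow rigorously within Euclidean algebraic quantum field theory. They expand the Lagrangian to second order around a background map, and they read the Ricci tensor off the scaling of a Wick square. This is a statement at first order in perturbation theory. It leaves open whether there is a field theory behind the expansion, and whether the Ricci flow governs its correlation functions.

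These questions have a long history. The hierarchical $O(N)$ model was constructed in \cite{GK86}, and parts of Ba{\l}aban's programme were adapted to Sigma models in \cite{Gos,DST}. Recently OpenAI announced a construction of the continuum limit for the target $S^2$, with uniqueness and a mass gap \cite{OAI3}, as well as sharp mass bounds for $S^3$ \cite{OAI4}. See \cite{RR} for a different approach to spheres. We know of no published construction for complex projective spaces of complex dimension at least two, or for simple groups of higher rank.

In this paper we answer both questions for every closed isotropy irreducible manifold $(M,g)$ with $\mathrm{Ric}=\lambda g$, $\lambda>0$. Each eigenfunction $f$ of $-\Delta_g$, with eigenvalue $\mu$, yields a field $\Phi_f$. Our main result, Theorem \ref{thm:main}, states that the lattice fields have subsequential continuum limits on $\R^2$. Every limit satisfies the Osterwalder--Schrader axioms, except possibly clustering, and it is not Gaussian. The leading short distance asymptotics of all its correlation functions are determined. For instance
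\begin{equation}\label{eq:two}
\E\,\Phi_f(0)\Phi_f(x)\sim\Big(\frac{\lambda}{2\pi}\log\frac1{|x|}\Big)^{\mu/\lambda}\frac1{\operatorname{vol}M}\int_Mf^2\qquad(x\to0).
\end{equation}
We prove neither uniqueness of the limit nor a mass gap. In these respects the result announced in \cite{OAI3} for $S^2$ is stronger.

The proof uses block spins in the tradition of Gaw\c edzki--Kupiainen \cite{GK80} and Ba{\l}aban, see \cite{Dim}, and polymer coordinates in that of Brydges--Yau \cite{BY}. Spins are averaged by their Riemannian centre of mass, a tool used for Sigma models in \cite{Car}. Two devices keep the argument short. First, the fluctuation field is sampled by a normalized kernel of finite range, so that no Gaussian cluster expansion is needed. Second, energies are localized with slowly varying weights, so that boundary terms are small compared with the cost of a large field. Chessboard estimates \cite{FILS} then remove the volume cutoff. For rotation invariance we use diagonal reflections and analytic continuation in the angle. This method appears in \cite{Qiu,Rot3,Rot2}, and \cite{Rot2} traces it to a suggestion of Sokal. We have to supplement it, since a square torus is not reflection positive along its diagonals.

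\medskip
In the next subsection we define the model and fix the notation. Section \ref{sec:step} constructs one exact renormalization step. In Section \ref{sec:flow} we iterate it, identify the Ricci flow and renormalize the fields. Section \ref{sec:limit} contains the main theorem. The Gaussian estimates are proved in Appendix \ref{app:gauss}, and rotation invariance in Appendix \ref{app:rot}.

\subsection{General Setting}\label{sec:setting}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. We assume that its isometry group $\mathsf G$ acts transitively, with irreducible isotropy representation. Then $\mathrm{Ric}=\lambda g$, and we assume $\lambda>0$. Let $\mathcal L$ be a continuous, symmetric, $\mathsf G$-invariant function on $M\times M$ with
\[
\mathcal L\ge c\,d_g^2,\qquad \mathcal L=\tfrac12d_g^2+O(d_g^4).
\]
Examples are $\frac12d_g^2$ and half the squared chordal distance of an equivariant isometric embedding. The latter gives the usual lattice actions. On a discrete torus $\Sigma$ the model is the probability measure $\langle\cdot\rangle$ on $M^\Sigma$ with density proportional to
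\begin{equation}\label{eq:bare}
F_0(\vp)=\exp\Big(-\beta\sum_{\text{bonds }zz'}\mathcal L(\vp_z,\vp_{z'})\Big).
\end{equation}
Let $E_\mu$ be the real eigenspace of $-\Delta_g$ with eigenvalue $\mu>0$, and put $\alpha=\mu/2\lambda$. Given a cutoff $\Lambda$, the field associated with $f\in E_\mu$ is
\begin{equation}\label{eq:field}
\Phi_f(x)=\beta^\alpha\,\tfrac14\sum_zf(\vp_z),\qquad \Phi_f(t)=\int t(x)\Phi_f(x)\,dx,
\end{equation}
where $z$ runs over the corners of the plaquette containing $\Lambda x$.

To a large coupling $\beta$ we attach $\ell=\log\beta$, the least powers of three $r\ge\ell^2$ and $R\ge\ell^{10}$, and
\[
L=R^j,\qquad p=\ell^{21j}\ge L^2,\qquad s=p/\ell^2 .
\]
The integer $j$ is large and fixed, and $\beta$ is always large depending on it. Constants $c,C$ never depend on $\beta$, on the torus or on the number of renormalization steps. \emph{Exponents in factors $R^C$ do not depend on $j$}, so $R^C/L$ is small. We write $\Ot(x)$ for a quantity bounded by $\ell^Cx$. A quantity is \emph{negligible} if it is $O(\beta^{-m})$ for all $m$, as is $e^{-cr}$.

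\begin{remark}\label{rem:flat}
Put $M_\beta=(M,\beta g)$. On a ball of radius $\Ot(1)$ in $M_\beta$ the following hold up to errors $\Ot(\beta^{-1})$, in $C^1$. The metric is Euclidean in normal coordinates. Two normal charts differ by a Euclidean motion. The centre of mass of finitely many points is their arithmetic mean. Here the centre of mass is the minimizer of the sum of the squared distances. It is unique for almost every configuration in $M$ \cite{AM}, and null sets will be ignored.
\end{remark}

\section{The Block Spin Transformation}\label{sec:step}

Our goal in this section is a class of densities which contains \eqref{eq:bare} and is stable under a block spin step. We begin with the flat model to which these densities are compared.

\subsection{The Gaussian model}

Let $L_0,L_1,\dots$ be powers of three and $a_k=L_0\cdots L_{k-1}$. The \emph{sites of level $k$} are the squares of side $a_k$ in $\Z^2$ centred on $a_k\Z^2$. They form a copy of $\Z^2$, and $q_k$ denotes the mean over them. Put $\sigma_0=0$ and $\sigma_{k+1}^2=1+\sigma_k^2/L_k^2$. For an $\R^n$-valued field $\vp$ of level $k$ let $u=u_k[\vp]$ minimize the sum over $z\in\Z^2$ of
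\[
e_k(z;\vp)=\frac14\sum_{z'\sim z}|u_z-u_{z'}|^2+\frac{|\vp_x-(q_ku)_x|^2}{2\sigma_k^2a_k^2},\qquad x\ni z .
\]
For $k=0$ we take $u=\vp$ and omit the last term. The map $u_k$ has an exponentially decaying kernel, so it extends to fields of polynomial growth. It preserves affine fields. Put $h_k(\theta;\vp)=\sum_z\theta(z)e_k(z;\vp)$ and $H_k=h_k(1;\cdot)$. Let $\E_k$ be the Gaussian measure $e^{-H_k}$ on fields modulo constants. It is the law of the block mean of the lattice free field plus white noise of variance $\sigma_k^2$.

For the rest of this section level $k$ is called \emph{fine} and has coupling $\beta$, with $L_k=L$. Level $k+1$ is called \emph{coarse} and has coupling $\beta'=(1+\gamma)\beta$, where $|\gamma|\le\beta^{-1/2}$. Coarse quantities carry a prime. A coarse site $y$ is a block of $L^2$ fine sites, and $q$ is the mean over it. Given $\vp'$, the field with weight $\exp(-H_k(\vp)-\frac12\|\vp'-q\vp\|^2)$ is $\psi+\zeta$. Here $\psi$ is linear in $\vp'$, while $\zeta$ is a centred Gaussian field whose law does not depend on $\vp'$. If $\vp'$ has law $\E_{k+1}$, then $\psi+\zeta$ has law $\E_k$. Minimizing in two stages gives
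\begin{equation}\label{eq:semigroup}
u_k[\psi]=u_{k+1}[\vp'],\qquad e_{k+1}(z;\vp')=e_k(z;\psi)+\frac{|\vp'_y-(q\psi)_y|^2}{2a_{k+1}^2},\quad y\ni z .
\end{equation}

The fine lattice is tiled by \emph{cells} $B$ of side $R$ centred on $R\Z^2$, and the coarse lattice by cells $b$ of side $R'$. Distances between cells are $\ell^\infty$ distances counted in cells, and connectedness refers to distance one. The squares $B^+$ and $B^*$ are concentric with $B$ and have sides $3R$ and $4R+1$. We write $\vp_B$ for the value of $\vp$ at the centre of $B$. Let $\theta_B$ be the piecewise bilinear function which is $1$ at the centre of $B$ and $0$ at all other centres. The same notation is used for $b$. If $\theta_b(B)$ is the value of $\theta_b$ at the centre of $B$, then
\[
\sum_b\theta_b=1,\qquad\theta_b=\sum_B\theta_b(B)\,\theta_B .
\]
To \emph{truncate} a field to a finite set means to replace its values outside the set by the mean of those inside. Let $h_B(\vp)$ be $h_k(\theta_B;\cdot)$ evaluated on the truncation to $B^*$. Put
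\begin{equation}\label{eq:norms}
N_B^2=\sum_{xx'\subset B^*}|\vp_x-\vp_{x'}|^2,\qquad
\cE_b=\sum_{xx'\subset b^+}|\vp_x-\vp_{x'}|^2+\sum_{y\in b^+}|\vp'_y-(q\vp)_y|^2,
\end{equation}
where $xx'$ runs over fine bonds.

\begin{lemma}\label{lem:gauss}
The following bounds hold uniformly in $k$.
\begin{enumerate}
\item[(a)] For neighbours $x,x'$ we have $|\vp_x-\vp_{x'}|^2\le Ch_k(1_{x\cup x'};\vp)$. Both $h_k(1_x;\vp)$ and the mean of $|u-\vp_x|^2$ over $x$ are at most $C\sum_{\text{bonds }e}e^{-c\,\mathrm{dist}(x,e)}|\nabla_e\vp|^2$.
\item[(b)] If $\vp'$ is truncated to $b^*$, then $\sup|\nabla\psi|+\|\nabla^2\psi\|_2\le R^CN'_b/L$. The kernel of $\vp'\mapsto\psi$ decays exponentially on the coarse scale.
\item[(c)] The spatial mean of the variance of a component of $u_k[\zeta]$ is $\mathfrak c_{k+1}-\mathfrak c_k$, where $\mathfrak c_k=\frac1{2\pi}\log a_k+O(1)$.
\end{enumerate}
\end{lemma}

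Next we describe $\zeta$ by local variables. Let $\delta_1,\delta_2$ be the distances from $r\Z$ of the coordinates of a coarse site. The site is of class 1 if $\max\delta_i\le r/4$. Otherwise it is of class 2 if $\min\delta_i\le r/8$, and of class 3 if not. The connected components $\Delta$ of a class are called \emph{patches}. They have diameter at most $r$, and patches of the same class are at least $r/8$ apart. We write $\theta_b(y)$ and $\theta_b(\Delta)$ for the means of $\theta_b$ over $y$ and $\Delta$.

\begin{lemma}\label{lem:flux}
There are linear expressions $\eta_\Delta=C_\Delta^{-1/2}(\vp|_\Delta-m_\Delta)$ and quadratic forms $J_{bb'}=-J_{b'b}$ in $(\vp,\vp')$ with the following properties. They act componentwise, they are unchanged if a constant is added to all fields, and they are covariant under the symmetries of the lattice of coarse cells.
\begin{enumerate}
\item[(a)] We have $c\le C_\Delta\le CL^2$. The vector $m_\Delta$ depends only on $\vp'$ and on the values of $\vp$ in earlier classes, within distance $r$ of $\Delta$. If the $\eta_\Delta$ are independent standard Gaussians, then $\vp$ has the mean and covariance of $\psi+\zeta$, up to negligible, exponentially decaying kernels.
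\item[(b)] The form $J_{bb'}$ vanishes if $\mathrm{dist}(b,b')>2$. It depends only on the fields in $b^+\cap b'^+$, and $|J_{bb'}|\le C(r/R)\cE_b$.
\item[(c)] Up to a negligible multiple of $\cE_b+N_b'^2$,
\[
\sum_B\theta_b(B)h_B+\frac12\sum_y\theta_b(y)|\vp'_y-(q\vp)_y|^2=h'_b+\frac12\sum_\Delta\theta_b(\Delta)|\eta_\Delta|^2+\sum_{b'}J_{bb'} .
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix \ref{app:gauss}. It is essential that the constant in Lemma \ref{lem:flux}(b) does not depend on $L$.

\subsection{Effective densities}

From now on $\vp$ takes values in $M_\beta$. We define $N_B$ with Riemannian distances, and we evaluate $h_B\ge0$ in normal coordinates at $\vp_B$. For a set $D$ of cells with $\kappa(D)$ connected components put
\[
\chi_B=1_{N_B\le\ell p},\qquad I_B=\chi_Be^{-h_B},\qquad G_B=e^{-s(p+N_B)},\qquad
\Gamma_D=e^{-p^2\kappa(D)}\prod_{B\in D}G_B\prod_{B\notin D}I_B .
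\]

\begin{definition}
An \emph{activity} $K$ assigns to each connected set of cells $X\neq\emptyset$ and each $D\subset X$ a bounded measurable function $K(X,D)$ of the spins in $\bigcup_{B\in X}B^*$. It is extended to all $X$ as the product over connected components, with $K(\emptyset,\emptyset)=1$. An \emph{effective density} is a function
\[
e^{-\sum_Bv_B}\,\Xi[K],\qquad\Xi[K]=\sum_{D\subset X}K(X,D)\,\Gamma_D,
\]
where $v_B$ is a bounded measurable function of the spins in $B^*$. We use the norms
\[
\|K\|=\sup_{X\text{ connected},\,D,\,\vp}1000^{|X|}|K(X,D)|,\qquad\|v\|=\sup_{B,\vp}\frac{|v_B|}{1+\min(N_B,\ell p)^4}.
\]
\end{definition}

No smoothness is required. The set $D$ records where only a crude bound on the density is known.

\begin{example}\label{ex:bare}
The density $F_0$ is of this form. Split its exponent into terms $\mathcal L_B$, weighting each bond with the mean of $\theta_B$ at its endpoints. By Remark \ref{rem:flat}, $v_B=\chi_B(\mathcal L_B-h_B)$ is $\Ot(\beta^{-1})$. Put $K(X,D)=0$ for $D\ne X$, and
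\[
K(X,X)=e^{p^2}\prod_{B\in X}e^{v_B-\mathcal L_B}G_B^{-1}
\]
if $X$ is the $3$-neighbourhood of its cells with $\chi_B=0$, and $K(X,X)=0$ otherwise. In the first case $\sum_{B\in X}\mathcal L_B\ge c\sum_{B\in X}\max(N_B,\ell p)^2$. Hence $\|K\|$ is negligible.
\end{example}

\subsection{One renormalization step}

The following objects are defined with the distance $d$ and the volume of $M_{\beta'}$. Let $o_y$ be the centre of mass of the spins in the block $y$. The block spin kernel is the probability density
\[
Q(\vp,\vp')=\prod_yQ_y,\qquad Q_y=\mathrm{const}\cdot e^{-d(o_y,\vp'_y)^2/2}.
\]
We define $\cE_b$ as in \eqref{eq:norms}, with distances and with $o_y$ in place of $(q\vp)_y$.

We evaluate $\eta_\Delta$ in normal coordinates at the centre of mass of $\vp'|_\Delta$. Let $\nu_\Delta$ be the probability density for $\vp|_\Delta$ proportional to $e^{-|\eta_\Delta|^2/2}$. For each $\vp'$ the product $\nu=\prod_\Delta\nu_\Delta$ is a probability density in $\vp$, which samples the three classes in turn. We also write $\nu[\cdot]$ for its expectation. The spins in $b^+$ depend only on $\vp'|_{b^*}$ and on the random choices made in $b^*$. In particular $\nu$ has a finite range of dependence.

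We evaluate $J_{bb'}$ in normal coordinates at the centre of mass of $\vp'|_{b^+\cap b'^+}$, and we clip its value to $[-p^2/\ell,p^2/\ell]$. It remains antisymmetric.

A cell $b$ is \emph{calm} if $\chi'_b=1$, $\cE_b\le\ell^6p^2$, and $\chi_B=1$ whenever $\theta_b(B)>0$. Let $1_b$ be the indicator of this event. On it define $\varrho_b$ by
\begin{equation}\label{eq:rho}
c_0\,e^{\sum_{b'}J_{bb'}}\prod_BI_B^{\theta_b(B)}\prod_yQ_y^{\theta_b(y)}=e^{-\varrho_b}\,I'_b\prod_\Delta\nu_\Delta^{\theta_b(\Delta)} .
\end{equation}
The constant $c_0$ matches the normalizations of the flat Gaussian densities on the two sides, and $|\log c_0|\le L^3$. By Lemma \ref{lem:flux}(b) the clipping has no effect when $b$ is calm. Lemma \ref{lem:flux}(c) and Remark \ref{rem:flat} therefore give
\begin{equation}\label{eq:rho0}
\varrho_b=\varrho_b^0-\gamma\sum_B\theta_b(B)h_B,\qquad\varrho_b^0=\Ot(\beta^{-1}),
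\end{equation}
where $\varrho_b^0$ is obtained by evaluating also the $h_B$ in $M_{\beta'}$.

For a function $A$ of the spins in $B^*$ and a point $o\in M$ put $A^\flat(\xi)=A(\exp_o(\xi-\xi_B))$, where $\xi$ takes values in $T_oM\cong\R^n$.

\begin{lemma}\label{lem:sample}
Suppose $\chi'_b=1$. Put $o=\vp'_b$ and compute $\psi$ from the normal coordinates of $\vp'$ at $o$, truncated to $b^*$. Then $\nu[1-1_b]$ is negligible. If $\theta_b(B)>0$ and $A$ is a $\mathsf G$-invariant function of the spins in $B^*$ with $|A|\le1$, then
\[
\nu[A]=\E_\zeta A^\flat(\psi+\zeta)+\Ot(\beta^{-1/2}).
\]
If $A$ depends linearly and equivariantly on $f\in E_\mu$ and $|A|\le|f|$, the same holds with error $\Ot(\beta^{-1/2})|f|$.
\end{lemma}

\begin{proof}
Go through the three classes, for the patches on which $\vp|_{b^+}$ depends. Suppose the data entering $m_\Delta$ lie within distance $\Ot(1)$ of $o$. The volume density in normal coordinates is at most one, so the event $|\eta_\Delta|>\ell Lr$ has negligible probability. Outside this event $\nu_\Delta$ equals its flat counterpart in the chart at $o$, up to a factor $1+\Ot(\beta^{-1})$. Hence the law of $\xi=\exp_o^{-1}\vp|_{b^+}$ is within total variation $\Ot(\beta^{-1})$ of that of $\psi+\zeta$. Moreover events of negligible probability for the second law have negligible probability for the first.

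The energy of $\zeta$ on $b^+$ is at most $(\ell LR)^2$, except with negligible probability. Then \eqref{eq:semigroup} and Lemma \ref{lem:gauss} give
\[
\cE_b^{1/2}\le C(N_b'+\ell LR),\qquad N_B\le R^CN'_b/L+C\ell LR,
\]
so $b$ is calm.

Finally choose $\mathsf g\in\mathsf G$ with $\mathsf go=\vp_B$, using a smooth local section of $\mathsf G\to M$ through the identity. On balls of radius $\Ot(1)$ the map $\xi\mapsto(\xi_B,\exp_o^{-1}\mathsf g^{-1}\vp)$ is within $\Ot(\beta^{-1/2})$ of $\xi\mapsto(\xi_B,\xi-\xi_B)$ in $C^1$. The two images of the Gaussian law are therefore within $\Ot(\beta^{-1/2})$ in total variation. It remains to use the invariance of $A$, or its equivariance and $|f\circ\mathsf g-f|=\Ot(\beta^{-1/2})|f|$.
\end{proof}

We call a connected set $X$ \emph{small} if $|X|\le R$. The symbol $\simeq$ means equality up to a factor $e^{c|\Sigma|}$, where $c$ may depend on the couplings but not on the torus or on the perturbations.

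\begin{proposition}\label{prop:step}
Let $\beta^{-1}+|\gamma|\le\delta\le\beta^{-1/10}$ and $\|K\|\le\delta$. For each $b$ let $V_b$ be a function of $\vp|_{b^+}$ and $\vp'|_{b^*}$ with $|V_b|\le\delta(1+\cE_b^{1/2})$. Complex values are allowed. Then
\[
\int Q\,e^{-\sum_bV_b}\,\Xi[K]\,d\vp\simeq e^{-\sum_bv'_b}\,\Xi'[K'],
\]
where $(v',K')$ depends holomorphically on $(V,K)$, $\|K'\|=\Ot(\delta^2)$, and
\begin{equation}\label{eq:vprime}
v'_b=\chi'_b\,\nu\Big[1_b(\varrho_b+V_b)-\sum_{X\text{ small}}\frac{|X\cap b|}{|X|}K(X,\emptyset)\Big]+\Ot(\delta^2).
\end{equation}
The construction is local, and it commutes with $\mathsf G$ and with the symmetries of the lattice of coarse cells.
\end{proposition}

\begin{proof}
\emph{Step 1: separation of the large fields.} Fix a term $(X,D)$ of $\Xi[K]$. A cell $b$ is \emph{flagged} if $b^+$ meets $D$, or $\chi'_b=0$, or $\cE_b>\ell^6p^2$. In the last two cases we say that it is flagged by the field. Let $S$ be the $3$-neighbourhood of the flagged cells. For a component $Z$ of $S$ put $\theta_Z=\sum_{b\in Z}\theta_b$, and let $D_Z$ be the part of $D$ inside $Z$. Then $D_Z$ is a union of components of $D$. Moreover $\theta_Z=1$ on $D_Z$, and on $b^*$ for every flagged $b\in Z$. Define the cost
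\[
W_Z=p^2\kappa(D_Z)+\sum_{B\in D_Z}s(p+N_B)+\sum_{B\notin D}\theta_Z(B)h_B+\frac12\sum_y\theta_Z(y)\,d(o_y,\vp'_y)^2,
\]
and put
\[
\omega_Z=1_Z\,e^{-W_Z}\prod_{b\in Z}c_1e^{-V_b+\sum_{b'}J_{bb'}}\prod_\Delta\nu_\Delta^{-\theta_Z(\Delta)},\qquad
P_b=\chi'_b\big(1_b\,e^{-\varrho_b-V_b}-1\big).
\]
Here $c_1$ is $c_0$ times the normalization of $Q$ on one cell. The indicator $1_Z$ requires that $Z$ be the $3$-neighbourhood of its flagged cells, and that $\chi_B=1$ for all $B\notin D$ with $\theta_Z(B)>0$. Since $\sum_{b,b'}J_{bb'}=0$, equation \eqref{eq:rho} gives
\begin{equation}\label{eq:split}
\Gamma_D\,Q\,e^{-\sum V_b}\simeq\nu\sum_S\ \prod_{b\notin S}I'_b(1+P_b)\prod_Z\omega_Z .
\end{equation}
The sum runs over all sets $S$ containing the cells flagged by $D$. For given fields only the set defined above can contribute.

Call $Z$ \emph{marked} if $\prod_{b\in Z}I'_b<e^{-p^2/2}$. Let $\hat\omega_Z$ be $\omega_Z$ divided by $e^{-p'^2}\prod_{b\in Z}G'_b$ if $Z$ is marked, and by $\prod_{b\in Z}I'_b$ if not. If $D'$ is the union of the marked components, the summand in \eqref{eq:split} equals $\Gamma'_{D'}\prod_{b\notin S}(1+P_b)\prod_Z\hat\omega_Z$.

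\smallskip
\emph{Step 2: the large field bound.} Let $\pi_\Delta$ be the probability density for $\vp|_\Delta$ proportional to $\exp(-L^{-3}\sum_{y\in\Delta}\sum_{x\in y}d(\vp_x,\vp'_y))$. We claim that
\begin{equation}\label{eq:large}
|\hat\omega_Z|\le e^{-p|Z|}\prod_\Delta(\pi_\Delta/\nu_\Delta)^{\theta_Z(\Delta)} .
\end{equation}
For any point $m\in M$, the minimality of $o_y$ and the triangle inequality give $d(o_y,m)\le2L^{-2}\sum_{x\in y}d(\vp_x,m)$. Let $y,y'$ be neighbours. Averaging over lattice paths with one corner, we get $d(o_y,o_{y'})\le CL^{-1}\sum_{xx'\subset y\cup y'}d(\vp_x,\vp_{x'})$. Put
\[
\mathsf a_y=\tfrac12d(o_y,\vp'_y)^2+\sum_{B\subset y,\,B\notin D}h_B,\qquad\mathsf n_y=\sum_{B\subset y,\,B\in D}N_B .
\]
If $\chi_B=1$, then by Lemma \ref{lem:gauss}(a) the energy of the bonds meeting $B$ is at most $Ch_B$. For $B\in D$ the sum of their lengths is at most $CRN_B$. Hence, if $\omega_Z\neq0$ and $\theta_Z>0$ on the blocks involved,
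\begin{equation}\label{eq:poincare}
\begin{split}
d(\vp'_y,\vp'_{y'})&\le C(\mathsf a_y+\mathsf a_{y'})^{1/2}+C\frac RL(\mathsf n_y+\mathsf n_{y'}),\\
\cE_b^{1/2}&\le C\Big(\sum_{y\in b^+}\mathsf a_y\Big)^{1/2}+C\sum_{y\in b^+}\mathsf n_y .
\end{split}
\end{equation}
For flagged $b\in Z$ put $W_b=\sum_{y\in b^*}(\mathsf a_y+s\mathsf n_y)$. Then $\sum_bW_b\le CW_Z$, and
\[
\cE_b^{1/2}\le C\big(W_b^{1/2}+W_b/s\big),\qquad N'_b\le C\big(W_b^{1/2}+RW_b/(Ls)\big).
\]
In particular a cell flagged by the field has $W_b\ge c\ell p^2$. A component of $D$ with $m$ cells costs at least $p^2+mp^2/\ell^2$, and it flags at most $C(1+m/L)$ coarse cells. It follows that
\[
W_Z\ge p^2,\qquad p^2|Z|\le CW_Z,\qquad\sum_{b\in Z}\big(p^2/\ell+\cE_b^{1/2}+sN'_b\big)\le CW_Z/\ell .
\]
Up to a constant, the last summand dominates each of $p$, $|\log c_1|$, $|V_b|$, $\sum_{b'}|J_{bb'}|$, $-\log G'_b$ and $-\sum_\Delta\theta_b(\Delta)\log\pi_\Delta$. For the last of these we use that $d(\vp_x,\vp'_y)\le C(L\cE_b)^{1/2}$ when $x\in y\in b^+$. Therefore
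\[
|\omega_Z|\le e^{-(1-C/\ell)W_Z-p|Z|}\prod_{b\in Z}G'_b\prod_\Delta(\pi_\Delta/\nu_\Delta)^{\theta_Z(\Delta)} .
\]
This proves \eqref{eq:large} for unmarked $Z$.

Since $p'^2=p^2+o(1)$, for marked $Z$ it suffices to show that $W_Z\ge(1+c)p^2$. Suppose $W_Z\le\frac32p^2$. Then no cell of $Z$ is flagged by the field, $\kappa(D_Z)=1$ and $|Z|\le C$. The marking now means $\sum_{b\in Z}h'_b>p^2/2$. The functions $\theta_b$ vary by at most $C/R$ between neighbouring coarse sites. So Lemma \ref{lem:gauss}(a) and \eqref{eq:poincare} give
\[
\sum_{b\in Z}h'_b\le C\sum_{yy'}\Big(\min_{y\cup y'}\theta_Z\Big)d(\vp'_y,\vp'_{y'})^2+C\frac{\ell^2p^2}R\le CW^\circ+C\Big(\frac{RW^\circ}{Ls}\Big)^2+o(p^2),
\]
where $W^\circ=W_Z-p^2\le p^2/2$. The second term on the right is $o(p^2)$. Hence $W^\circ\ge cp^2$, and \eqref{eq:large} is proved.

\smallskip
\emph{Step 3: integration.} Let $\mathcal P$ be a set of cells outside $S$. We claim that
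\begin{equation}\label{eq:product}
\nu\Big[\prod_{b\in\mathcal P}|P_b|\prod_Z|\hat\omega_Z|\Big]\le(\ell^C\delta)^{|\mathcal P|}e^{-p|S|/2}.
\end{equation}
Use \eqref{eq:large} and $\nu_\Delta^{1-\theta}\pi_\Delta^\theta\le(1-\theta)\nu_\Delta+\theta\pi_\Delta$, with $\theta=\sum_Z\theta_Z(\Delta)$. This bounds the left side by $e^{-p|S|}$ times the expectation of $\prod|P_b|$ under a modified probability measure, whose kernels differ from the $\nu_\Delta$ only near $S$.

Now $|P_b|\le1$ and $|P_b|\le\Ot(\delta)+\chi_b'(1-1_b)$. At most $C|S|$ cells lie within distance $5$ of $S$. For these we use the first bound and $\delta^{-C}\le e^{p/2}$. For the other cells we use the second bound and expand the product. Any set of such cells contains a fixed fraction with disjoint squares $b^*$. For that fraction the indicators $\chi_b'(1-1_b)$ are independent, and they have negligible means by Lemma \ref{lem:sample}. This gives \eqref{eq:product}.

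\smallskip
\emph{Step 4: resummation.} Define
\[
v'_b=-\chi'_b\,\nu\Big[P_b+\sum_{X\text{ small}}\frac{|X\cap b|}{|X|}K(X,\emptyset)\Big].
\]
Then $v'_b=\Ot(\delta)$ and \eqref{eq:vprime} holds. Insert $1=e^{-\sum v'_b}\prod_b(1+(e^{v'_b}-1))$, and expand this product and $\prod(1+P_b)$. Give each fine component $X$ a root cell, dividing its weight by $|X|$. Each term is then $\Gamma'_{D'}$ times the $\nu$-expectation of a product of \emph{objects}. Let $\hat b$ be the square of $5\times5$ cells centred at $b$. The objects and their supports are the following:
\begin{itemize}
\item a factor $P_b$ or $e^{v'_b}-1$, or a pair $(X,D)$ with $X$ small and rooted in $b$, with support $\hat b$;
\item a rooted pair $(X,D)$ with $X$ not small, or a marked or unmarked $Z$, with support the union of the $\hat b$ over the cells $b$ that it meets.
\end{itemize}
All compatibility conditions relate objects with overlapping supports. Families of objects with disjoint supports are independent under $\nu$. Let $K'(Y,D')$ be the sum of the expectations of all terms whose supports have union $Y$ and whose marked set is $D'$. We multiply it by $\prod_{b\in Y\setminus D'}\chi'_b$, a factor already present in $\Gamma'_{D'}$. Then $K'$ factorizes over the components of $Y$, and the asserted identity holds.

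By \eqref{eq:product} a term is bounded by a product of weights, namely $\delta\,1000^{-|X|}/|X|$ for a rooted pair, $e^{-p|Z|/2}$ for a set $Z$, and $\Ot(\delta)$ for the other objects. Multiply each weight by $(1000e)^{|\mathrm{support}|}$. Let $\mathfrak s$ be the maximum over $b$ of the sum of these numbers over the objects whose support contains $b$. At most $(8e)^m$ connected sets of $m$ cells contain a given cell, and a pair $(X,D)$ has a support of at most $C(1+|X|/L)$ cells. Hence $\mathfrak s=\Ot(\delta)$, and the objects of the second kind contribute negligibly. The terms with at least two objects contribute to $1000^{|Y|}|K'(Y,D')|$ at most
\[
e^{-|Y|}\sum_{m\ge2}\frac{(|Y|\mathfrak s)^m}{m!}\le\mathfrak s^2 .
\]
The single objects of the first kind with support $\hat b$ add up to $e^{v'_b}-1-v'_b$. Thus $\|K'\|=\Ot(\delta^2)$. Holomorphy and covariance are evident from the formulae.
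\end{proof}

\section{The Running Coupling and the Ricci Flow}\label{sec:flow}

We now iterate Proposition \ref{prop:step}. The coupling $\beta'$ is chosen so that the linear term in \eqref{eq:vprime} contracts.

\subsection{Contraction and the one-loop term}

Let $A$ be a measurable function of a flat field on $B^*$, unchanged by the addition of constants. Fix a unit vector $\mathsf e_1\in\R^n$, and define the \emph{stiffness}
\[
\st_k(A)=R^{-2}\,\partial_w^2\big|_{w=0}\,\E_kA(\vp+wx_1\mathsf e_1).
\]
Since $u_k$ preserves affine fields, $\st_k(h_B)-1$ is negligible. We write $A_B$ for the translates of $A$ to the various cells.

\begin{lemma}\label{lem:contract}
Suppose $|A|\le1+N_B^4$, and let $\vp'$ be truncated to $b^*$. Then $|\E_kA|+|\st_k(A)|\le R^C$, and the following hold.
\begin{enumerate}
\item[(a)] $|\E_\zeta A_B(\psi+\zeta)-\E_kA|\le R^CL^{-1}(1+N_b'^4)$.
\item[(b)] Let $A$ be invariant under the isotropy group and the symmetries of the square, with $\st_k(A)=0$. Then $\sum_B\theta_b(B)\E_\zeta A_B(\psi+\zeta)$ differs by at most $R^CL^{-1}(1+N_b'^4)$ from a constant of size at most $R^CL^2$.
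\end{enumerate}
\end{lemma}

\begin{proof}
Consider fields on $B^*$ modulo constants. By Lemma \ref{lem:gauss}(a) their covariance under $\E_k$ lies between $R^{-C}$ and $R^C$. The covariance of $\zeta$ is smaller by that of $\psi$ under $\E_{k+1}$, which is $O(R^CL^{-2})$ by Lemma \ref{lem:gauss}(b).

Put $\mathcal A(\psi)=\E_\zeta A_B(\psi+\zeta)$ and $\mathcal A_0(\psi)=\E_kA_B(\psi+\vp)$, and let derivatives act on the Gaussian densities. At $\psi=0$ the derivatives of $\mathcal A$ and $\mathcal A_0$ of order at most two are $O(R^C)$, and they differ by $O(R^CL^{-2})$. The function $\mathcal A$ differs from its Taylor polynomial of order two by at most $R^C(N_B(\psi)^3+N_B(\psi)^4)$. Since $N_B(\psi)\le R^CN'_b/L$, we obtain (a).

In case (b) the first derivative of $\mathcal A_0$ at zero vanishes, because the isotropy group fixes no nonzero vector. On affine fields $x_1w_1+x_2w_2$ its Hessian is a multiple of $|w_1|^2+|w_2|^2$, by irreducibility and by the symmetries of the square. That multiple is zero by hypothesis. So the Hessian evaluated on $\psi$ is at most $R^C\sup|\nabla\psi|\,\|\nabla^2\psi\|_{\ell^2(B^*)}$. The sum of these terms over the $O(L^2)$ cells is at most $R^CN_b'^2/L$, by Cauchy--Schwarz and Lemma \ref{lem:gauss}(b). All other contributions to $\mathcal A(\psi)-\mathcal A(0)$ are at most $R^CL^{-3}(1+N_b'^4)$ per cell.
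\end{proof}

\begin{lemma}\label{lem:oneloop}
Let $A=\chi'_b\,\nu[1_b\varrho_b^0]$. There are numbers $\mathfrak d_k=\Ot(1)$, depending only on the Gaussian data of level $k$, such that
\[
\beta'\st_{k+1}(A^\flat)=-\frac\lambda{2\pi}\log L+\mathfrak d_{k+1}-\mathfrak d_k+\Ot(\beta^{-1/2}).
\]
\end{lemma}

\begin{proof}
In normal coordinates the metric of $M_{\beta'}$ is the Euclidean one plus $g^{(2)}/\beta'+\Ot(\beta^{-3/2})$, where $g^{(2)}$ is a quadratic polynomial. Let a dot denote the first variation with respect to the metric in the direction $g^{(2)}$. Then $\varrho_b^0=\dot\varrho_b/\beta'+\Ot(\beta^{-3/2})$ on calm cells, where
\begin{equation}\label{eq:dot}
\dot\varrho_b=\sum_B\theta_b(B)\dot h_B-\dot h'_b-\sum_y\theta_b(y)(\log Q_y)^{\textstyle\cdot}+\sum_\Delta\theta_b(\Delta)(\log\nu_\Delta)^{\textstyle\cdot}-\sum_{b'}\dot J_{bb'}
\end{equation}
is a polynomial with coefficients $\Ot(1)$. We work modulo polynomials with negligible coefficients.

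The quantity $\varrho^0_b$ is defined intrinsically and vanishes for a flat metric. Hence $\dot\varrho_b$ depends only on the linearized curvature of $g^{(2)}$. In particular it is invariant under translations of $\R^n$, and we may compute it in Fermi coordinates along $\mathsf e_1$. In these coordinates $g^{(2)}$ depends only on the component $\xi^\perp$ orthogonal to $\mathsf e_1$. The quadratic form $g^{(2)}_{11}$ is minus the Jacobi operator of $\mathsf e_1$, so its trace is $-\lambda$. We need the coefficient of $w^2$ in
\[
\E\,\dot\varrho_b(\vp+wx_1\mathsf e_1,\ \vp'+Lwy_1\mathsf e_1),
\]
where $\vp$ has law $\E_k$ and $\vp'=q\vp$ plus standard white noise.

The separate terms of \eqref{eq:dot} are not translation invariant in $\R^n$. We therefore extend $\E$ to all polynomials by Wick's rule, giving each component of $\vp$ the covariance $\mathcal G_k(x,x')=-\frac12\E_k(\vp^1_x-\vp^1_{x'})^2$. This kernel is a Green function of $H_k$. So Gaussian integration by parts still holds, and $\zeta$ is still uncorrelated with $\vp'$ and has its usual covariance.

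We may thus integrate $(\log Q_y)^{\textstyle\cdot}$ first over $\vp'_y$, and $(\log\nu_\Delta)^{\textstyle\cdot}$ first over $\eta_\Delta$. Both kernels are normalized for every metric, so only the variations of the volume densities remain. These depend on $\xi^\perp$ alone and contain no $w$. Next, translations along $\mathsf e_1$ preserve $g^{(2)}$, so $\E\dot J_{bb'}$ depends only on $b-b'$. It is odd, and its sum over $b'$ vanishes.

The polynomial $\dot h_B$ is homogeneous of degree four. Its coefficient of $w^2$ is $\frac12R^2g^{(2)}_{11}(\vp_B^\perp)$ plus quadratic terms containing at least one gradient. Indeed, under a constant shift $\xi^\perp$ the part quadratic in $\xi^\perp$ is the variation of $h_B$ in the constant direction $g^{(2)}(\xi^\perp)$. Write the expectation of this coefficient as $\frac12R^2\mathfrak h_k$, so that $\mathfrak h_k=\Ot(1)$.

The covariance of $\vp'$ is $\mathcal G_{k+1}+\mathfrak v_{k+1}-\mathfrak v_k$, where
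\[
\mathfrak v_k=\sigma_k^2+a_k^{-4}\sum_{z,z'\in x}\mathcal G_0(z,z')=-\frac1{2\pi}\log a_k+O(1).
\]
The constant $\mathfrak v_{k+1}-\mathfrak v_k$ affects only the term of $\dot h'_b$ without gradients. Since $\sum_B\theta_b(B)=(LR'/R)^2$, the required coefficient is
\[
\tfrac12(LR')^2\big(\mathfrak h_k-\mathfrak h_{k+1}+\lambda(\mathfrak v_{k+1}-\mathfrak v_k)\big).
\]
This is the claim, with $\mathfrak d_k=\lambda(\mathfrak v_k+\frac1{2\pi}\log a_k)-\mathfrak h_k$.
\end{proof}

\subsection{Iteration}

Let $F_k$ be the density of the block spin $\vp^{(k)}$ after $k$ steps. From now on $\beta=\beta_0$ is the bare coupling. At level $k$ the parameters and the symbol $\Ot$ refer to the running coupling $\beta_k$.

\begin{theorem}\label{thm:flow}
There is $\beta_*$ such that for every $\beta\ge\beta_*$ there are couplings $\beta_0,\dots,\beta_N$, with $\beta_N$ the first one below $\beta_*$, and with the following properties. Put
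\[
\Lambda=a_NR_N,\qquad\varepsilon_k=a_kR_k/\Lambda .
\]
Call a torus \emph{admissible} if its nonzero periods lie in $\Lambda\Z^2$ and have length at least $50\Lambda$. On every admissible torus, for $k\le N$,
\begin{equation}\label{eq:ind}
F_k\simeq e^{-\sum v_{k,B}}\,\Xi[K_k],\qquad\|v_k\|\le\ell_k^{C_1}\beta_k^{-1},\qquad\|K_k\|\le\beta_k^{-7/4}.
\end{equation}
Moreover there are numbers $\tilde\beta_k=\beta_k+\Ot(1)$ such that
\begin{equation}\label{eq:flow}
\tilde\beta_{k+1}\,g=\tilde\beta_k\,g-\frac{\log L_k}{2\pi}\,\mathrm{Ric}+\Ot(\beta_k^{-1/2})\,g .
\end{equation}
Consequently, uniformly in $\beta$,
\begin{equation}\label{eq:scale}
\beta_k=\frac\lambda{2\pi}\log\frac1{\varepsilon_k}+O(\beta_k^{1/2}\log^C\beta_k),\qquad\log\Lambda=\frac{2\pi}\lambda\beta+O(\beta^{1/2}\log^C\beta).
\end{equation}
\end{theorem}

\begin{proof}
Example \ref{ex:bare} starts the induction. We also maintain that $v_k$ is real and invariant under $\mathsf G$ and the symmetries of the cell lattice. By locality, $v_k$ and the activities of small sets at levels below $N$ are given by the same formulae as on $\Z^2$. So the shape of the torus affects neither this symmetry nor the couplings.

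Given \eqref{eq:ind}, put
\[
\gamma_k=\st_k(v_k^\flat)/\st_k(h_B),\qquad\beta_{k+1}=(1+\gamma_k)\beta_k .
\]
Then $|\gamma_k|\le R^C\|v_k\|$. Apply Proposition \ref{prop:step} with $V_b=\sum_B\theta_b(B)v_{k,B}$ and $\delta=\Ot(\beta_k^{-1})$. This gives the bound on $K_{k+1}$. By \eqref{eq:rho0}, \eqref{eq:vprime} and Lemma \ref{lem:sample},
\begin{equation}\label{eq:vnext}
v'_b=\chi'_b\sum_B\theta_b(B)\,\E_\zeta(v_k^\flat-\gamma_kh)_B(\psi+\zeta)+\chi'_b\,\nu[1_b\varrho_b^0]+\Ot(\beta_k^{-3/2}).
\end{equation}
Lemma \ref{lem:contract}(b) applies to the first sum. Define $v_{k+1}$ by subtracting from $v'$ the constant provided there. Where $\chi_b'=0$, this constant is small compared with $\|v_k\|(\ell'p')^4$. For $j$ large we obtain
\[
\|v_{k+1}\|\le\tfrac12\|v_k\|+\ell_k^C\beta_k^{-1},
\]
where $C$ does not depend on $C_1$ once $\beta_*$ is large. Choosing first $C_1>C$ and then $\beta_*$ closes the induction.

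The first sum in \eqref{eq:vnext} has negligible stiffness. Indeed, averaging $\psi+\zeta$ over $\E_{k+1}$ restores $\E_k$, and affine shifts of $\vp'$ are affine shifts of $\psi$. Lemma \ref{lem:oneloop} therefore gives
\[
\beta_{k+2}-\beta_{k+1}=-\frac\lambda{2\pi}\log L_k+\mathfrak d_{k+1}-\mathfrak d_k+\Ot(\beta_k^{-1/2}).
\]
This is \eqref{eq:flow} with $\tilde\beta_k=\beta_{k+1}-\mathfrak d_k$. In particular $\tilde\beta_k$ decreases by at least one in each step, so $N$ is finite. Summing \eqref{eq:flow} from $k$ to $N-1$ gives \eqref{eq:scale}.
\end{proof}

\begin{remark}\label{rem:ricci}
Put $\beta(\varepsilon)=\frac\lambda{2\pi}\log\frac1\varepsilon$ and $\tau=\frac1{4\pi}\log\varepsilon$. Then $g(\tau)=\beta(\varepsilon)g$ is the ancient solution of $\partial_\tau g=-2\,\mathrm{Ric}$ which becomes extinct at $\tau=0$. By \eqref{eq:scale} it is asymptotic to the effective target metric at distance $\varepsilon$. For $f\in E_\mu$ the function $\beta(\varepsilon)^\alpha f$ solves the heat equation $\partial_\tau=\Delta_{g(\tau)}$.
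\end{remark}

\subsection{Renormalization of the fields}

Fix $\mu$, on which constants may now depend. For $f\in E_\mu\otimes\mathbb C$ and a cell $B$ of level $k$ we define $f_B(\vp)$ as an average over $z\in\Z^2$ with weights proportional to $\theta_B(z)$. If $k=0$ or $\chi_B=0$, we average $f(\vp_x)$, where $x\ni z$. Otherwise we use normal coordinates at $\vp_B$, truncate them to $B^*$, and average the Taylor polynomial of $f$ of order two at the points $u_k[\vp](z)$. By Lemma \ref{lem:gauss}(a), for all configurations,
\begin{equation}\label{eq:lip}
|f_B-f(\vp_B)|\le\Ot(\beta_k^{-1/2})\,|f|\,(1+N_B).
\end{equation}

\begin{proposition}\label{prop:source}
There is $\beta_\mu$ such that, as long as $\beta_k\ge\beta_\mu$, there are linear maps of $E_\mu$,
\begin{equation}\label{eq:Z}
\cZ_k=(a_kR_k)^2(\beta_k/\beta)^\alpha\big(1+\Ot(\beta_k^{-1/2})\big),
\end{equation}
with the following property. If $|\cZ_kf|\le\beta_k^{1/3}$, then $k$ steps map $F_0\exp\sum_zf(\vp_z)$ to
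\[
\exp\Big(\sum_B\big[(\cZ_kf)_B-v_{k,B}-\tilde v_B\big]\Big)\,\Xi[K_k+\tilde K],\qquad\sup|\tilde v_B|+\|\tilde K\|\le\beta_k^{-1/4},
\]
with the same normalization factor as in \eqref{eq:ind}.
\end{proposition}

\begin{proof}
Write $\mathsf f=\cZ_kf$. We show inductively that $\cZ_k$ is equivariant, and that $(\tilde v,\tilde K)$ is holomorphic and equivariant in $\mathsf f$ and covariant under translations. If $\tilde v^{(1)}$ is the part of $\tilde v$ linear in $\mathsf f$, the inductive bounds are
\[
\|\tilde K\|\le\ell_k^{C_2}\big(\beta_k^{-3/2}|\mathsf f|+\beta_k^{-1}|\mathsf f|^2\big),\quad
\|\tilde v^{(1)}\|\le\ell_k^{C_3}\beta_k^{-3/2}|\mathsf f|,\quad
\|\tilde v-\tilde v^{(1)}\|\le\ell_k^{C_3}\beta_k^{-1}|\mathsf f|^2 .
\]
At level zero $\cZ_0=R_0^2$ and $\tilde v=\tilde K=0$.

Let $(\mathsf M\mathsf f)(o)$ be the expectation under $\E_k$ of $(\tilde v_B^{(1)})^\flat$, with base point $o$. The map $\mathsf M$ is linear and equivariant, and its norm is $\Ot(\beta_k^{-3/2})$. By irreducibility $g$ is induced by a bi-invariant metric on $\mathsf G$, so $\Delta_g$ is a Casimir operator. Hence $\mathsf M$ maps $E_\mu$ to itself. With $\mathsf n=(LR'/R)^2$ define $\cZ_{k+1}$ by
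\[
\mathsf f'=\mathsf n\Big(1-\frac{\mu(\mathfrak c_{k+1}-\mathfrak c_k)}{2\beta_k}-\mathsf M\Big)\mathsf f .
\]
Apply Proposition \ref{prop:step}, adding $\tilde K$ to $K_k$ and adding to $V_b$ the term
\[
\tilde V_b=\mathsf f'_b+\sum_B\theta_b(B)(\tilde v_B-\mathsf f_B).
\]
The leading terms cancel. By \eqref{eq:lip} and the definition of $\mathsf f'_b$, the perturbation has size $\epsilon=\Ot(\beta_k^{-1/2})|\mathsf f'|$ in the sense of Proposition \ref{prop:step}. The remainders $\Ot(\delta^2)$ in that proposition are holomorphic. By Cauchy's estimate they change by at most
\begin{equation}\label{eq:err}
\Ot\big((\beta_k^{-1}+\epsilon)\epsilon\big)=\Ot\big(\beta_k^{-3/2}|\mathsf f'|+\beta_k^{-1}|\mathsf f'|^2\big).
\end{equation}
For $\beta_\mu$ large the power of $\ell_k$ here does not depend on $C_2$ or $C_3$. This fixes $C_2$.

It remains to estimate $\nu[1_b\tilde V_b]$ when $\chi'_b=1$. On a calm cell all Taylor polynomials may be based at $\vp'_b$, at the cost of an error $\Ot(\beta_k^{-3/2})|\mathsf f'|$. By \eqref{eq:semigroup}, $u_k[\psi+\zeta]=u_{k+1}[\vp']+u_k[\zeta]$. Use Lemma \ref{lem:gauss}(c), the equation $\Delta_g\mathsf f=-\mu\mathsf f$, and the total variation bound $\Ot(\beta_k^{-1})$ from the proof of Lemma \ref{lem:sample}. Up to the same error we get
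\[
\nu[1_b\tilde V_b]=\sum_B\theta_b(B)\big(\nu[\tilde v_B]-(\mathsf M\mathsf f)(\vp'_b)\big).
\]
By Lemmas \ref{lem:sample} and \ref{lem:contract}(a), the linear part of the right side has norm at most $R^CL^{-1}\mathsf n\|\tilde v^{(1)}\|$. The rest has norm at most $R^C\mathsf n\|\tilde v-\tilde v^{(1)}\|$, and $\mathsf n|\mathsf f|^2\le2|\mathsf f'|^2/\mathsf n$. Both are therefore much smaller than the bounds to be proved. All other terms of the new $\tilde v$ are of the form \eqref{eq:err}, with a power of $\ell_k$ independent of $C_3$. By the Schwarz lemma they split into a linear part and a quadratic remainder of the required sizes. A large $C_3$ closes the induction.

By \eqref{eq:flow}, $\sum_{i<k}\Ot(\beta_i^{-3/2})=\Ot(\beta_k^{-1/2})$. A summation by parts, using Lemma \ref{lem:gauss}(c), then gives
\[
\sum_{i<k}\frac{\mathfrak c_{i+1}-\mathfrak c_i}{\beta_i}=\frac1\lambda\log\frac\beta{\beta_k}+\Ot(\beta_k^{-1/2}),
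\]
which yields \eqref{eq:Z}.
\end{proof}

\section{The Continuum Limit}\label{sec:limit}

We take $\Lambda$ from Theorem \ref{thm:flow} and work on the square torus of side $T\Lambda$, where $T\in200\mathbb N$. The fields \eqref{eq:field} then live on $\R^2/T\Z^2$.

The model is reflection positive across lattice lines, so the chessboard estimate \cite{FILS} holds in the following form. Tile the torus by congruent lattice squares $\square$, an even number in each direction, and let $A_\square\ge0$ depend on the spins in $\square$. Then
\[
\Big\langle\prod_\square A_\square\Big\rangle\le\prod_\square\langle\bar A_\square\rangle^{1/m},
\]
where $m$ is the number of squares and $\bar A_\square$ is the product of the $m$ mirror images of $A_\square$.

\begin{lemma}\label{lem:bounds}
Let $f\in E_\mu$. The following bounds are uniform in $\beta$ large and in the torus.
\begin{enumerate}
\item[(a)] On admissible tori, $\log\int F_0=c(\beta)|\Sigma|+O(\Lambda^{-2}|\Sigma|)$.
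\item[(b)] For bounded real $t$, $\ \langle e^{\Phi_f(t)}\rangle\le\exp\big(C_f\int|t|\log^\alpha(2+|t|)\big)$.
\item[(c)] Let $\beta_k$ be large. Let $\square$ be a square of side $2m\varepsilon_k$ with corners at centres of cells of level $k$, where $m\le\ell_k^C$ is a power of three. Then for every site $x$ of level $k$ in its interior and every $\mathsf q<\infty$,
\[
\big\|\beta_k^{-\alpha}|\square|^{-1}\Phi_f(1_\square)-f(\vp^{(k)}_x)\big\|_{L^{\mathsf q}}\le C_{f,\mathsf q}\,\beta_k^{-1/5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the number of cells of level $k$. We have $e^{N_B}I_B\le e^{\ell p}$, $e^{N_B}G_B\le1$ and $\operatorname{vol}M_{\beta_k}\le C\beta_k^{n/2}$. Hence, for all $v,K$ with $\sup|v_B|\le1$ and $\|K\|\le1$,
\begin{equation}\label{eq:upper}
\int e^{\sum N_B}\,\big|e^{-\sum v_B}\,\Xi[K]\big|\le\exp(\ell_k^C\mathcal N).
\end{equation}
For a lower bound we use $F_k\ge0$ and restrict all spins to one unit ball of $M_{\beta_k}$. There $I_B\ge e^{-CR^2}\ge G_B$. So $\Xi[K_k]/\prod I_B$ is the partition function of a gas of non-touching connected sets, with real activities at most $\|K_k\|500^{-|X|}$ in modulus. By the Koteck\'y--Preiss theorem \cite{KP} it is at least $e^{-\mathcal N}$. Thus
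\begin{equation}\label{eq:lower}
\int e^{-\sum v_{k,B}}\,\Xi[K_k]\ge\exp(-\ell_k^C\mathcal N).
\end{equation}
Taking $k=N$ gives (a).

Let $\mathfrak p(h)=T^{-2}\log\langle e^{h\Phi_f(1)}\rangle$. The source $h\beta^\alpha\Lambda^{-2}f$ becomes
\[
\mathsf f=h\varepsilon_k^2\beta_k^\alpha\big(1+\Ot(\beta_k^{-1/2})\big)f
\]
at level $k$. For large $|h|$ take the last level with $|\mathsf f|\le\beta_k^{1/3}$. Then $\beta_k$ is large, $|\mathsf f|\ge\beta_k^{1/4}$, and $\beta_k\le C\log|h|$ by \eqref{eq:scale}. Proposition \ref{prop:source}, together with \eqref{eq:lip}, \eqref{eq:upper} and \eqref{eq:lower}, gives
\[
\mathfrak p(h)\le\varepsilon_k^{-2}(C|\mathsf f|+\ell_k^C)\le C|h|\log^\alpha(2+|h|).
\]
If there is no such level, then $\beta\le C\log|h|$ and this bound is trivial. For bounded $h$ it follows from convexity and $\mathfrak p(0)=0$. The chessboard estimate for plaquettes and Jensen's inequality give $\langle e^{\Phi_f(t)}\rangle\le\exp\int\mathfrak p(t(x))\,dx$. This is (b).

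For (c) let $\mathsf X$ be the random variable inside the norm. Apply the chessboard estimate to the conditional expectation of $\exp(\pm\beta_k^{1/4}\mathsf X)$ given $\vp^{(0)}$. The reflections preserve the block structure, and different block spins are conditionally independent. So the product of the mirror images is a constant source, with
\[
\mathsf f=\pm\beta_k^{1/4}(2m)^{-2}\big(1+\Ot(\beta_k^{-1/2})\big)f,
\]
times $\exp(\mp\beta_k^{1/4}\sum_{x'}f(\vp^{(k)}_{x'}))$, where $x'$ runs over the images of $x$. There is one such image for every $(2m)^2$ cells. By \eqref{eq:lip} the two exponents at level $k$ cancel up to $\Ot(\beta_k^{-1/4})\sum_B(1+N_B)$. Then \eqref{eq:upper} and \eqref{eq:lower} give $\langle\exp(\pm\beta_k^{1/4}\mathsf X)\rangle\le\exp\ell_k^C$, which implies (c).
\end{proof}

We can now state the main result. Write $t^\varepsilon(x)=\varepsilon^{-2}t(x/\varepsilon)$, and recall $\beta(\varepsilon)=\frac\lambda{2\pi}\log\frac1\varepsilon$.

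\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed isotropy irreducible manifold with $\mathrm{Ric}=\lambda g$, $\lambda>0$, and let $\mathcal L$ be as in Section \ref{sec:setting}. For each $T$ the joint laws of the random distributions $\Phi_f$, $f\in\bigcup_\mu E_\mu$, are tight as $\beta\to\infty$. Any family of limit points $\mathbb P_T$ is tight as $T\to\infty$. All moments converge along convergent subsequences. Every limit point $\mathbb P$, with expectation $\E$, has the following properties.
\begin{enumerate}
\item It is invariant under $\mathsf G$ and under the Euclidean group of $\R^2$, it is reflection positive, and it obeys the bound of Lemma \ref{lem:bounds}(b). Its moments are the Schwinger functions of fields satisfying the Wightman axioms, except possibly uniqueness of the vacuum.
\item For $f_i\in E_{\mu_i}$ and $t_i\in C_c(\R^2)$,
\begin{equation}\label{eq:short}
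\lim_{\varepsilon\to0}\E\prod_{i=1}^m\beta(\varepsilon)^{-\mu_i/2\lambda}\,\Phi_{f_i}(t_i^\varepsilon)=\Big(\prod_{i=1}^m\int t_i\Big)\frac1{\operatorname{vol}M}\int_Mf_1\cdots f_m .
\end{equation}
\item For $f\ne0$ the field $\Phi_f$ is not Gaussian, and \eqref{eq:two} holds.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:bounds}(b) bounds the moments of order $m$ of any finite family of fields by $C^mm!\prod(\|t_i\|_1+\|t_i\|_2)$. This gives tightness, convergence of moments, and determination of the limit by its moments. Reflection positivity passes to the limit, as does invariance under $\mathsf G$, translations and the symmetries of the square. Invariance under all rotations is Proposition \ref{prop:rot}. The moment bound implies the linear growth condition of \cite{OS}. So the Osterwalder--Schrader reconstruction applies, without its clustering part. This proves 1.

For $t$ supported in a fixed ball, Lemma \ref{lem:bounds}(b) also gives
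\begin{equation}\label{eq:logbound}
\|\Phi_f(t^\varepsilon)\|_{L^{\mathsf q}}\le C_{f,\mathsf q}\,\|t\|_\infty\log^\alpha(2/\varepsilon),\qquad\varepsilon\le1 .
\end{equation}
Given a small $\varepsilon$ and a large $\beta$, choose $k$ with $\varepsilon_{k+1}\le\varepsilon<\varepsilon_{k+2}$. Then $\ell_k\le\varepsilon/\varepsilon_k\le\ell_k^C$. By \eqref{eq:scale}, $\beta_k/\beta(\varepsilon)\to1$ as $\varepsilon\to0$, uniformly in the cutoff.

Apply Lemma \ref{lem:bounds}(c) to one large square containing the origin and the support of $t^\varepsilon$. It shows that $f(\vp^{(k)}_x)-f(\vp^{(k)}_0)$ tends to zero in $L^{\mathsf q}$, uniformly for $x$ in that square. Apply it next to squares of side $2\varepsilon_k$, and approximate $t^\varepsilon$ by a function constant on these. The error of the approximation is controlled by \eqref{eq:logbound}. We obtain, uniformly in the cutoffs,
\[
\Big\|\beta(\varepsilon)^{-\alpha}\Phi_f(t^\varepsilon)-f(\vp_0^{(k)})\int t\Big\|_{L^{\mathsf q}}\longrightarrow0\qquad(\varepsilon\to0).
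\]
The point $\vp_0^{(k)}$ is the same for all $f$, and it is uniformly distributed by $\mathsf G$-invariance. This proves 2.

By \eqref{eq:short} suitable multiples of $\Phi_f(t^\varepsilon)$ converge in law to a bounded, nonconstant variable. This is impossible for a Gaussian field. By Appendix \ref{app:rot} the two-point function is continuous and radial away from the origin. By reflection positivity it is nonincreasing in $|x|$. Apply \eqref{eq:short} to two probability densities $t_1,t_2$ whose supports have all mutual distances below one, and then to two with all mutual distances above one. This gives the upper and the lower bound in \eqref{eq:two}.
\end{proof}

\begin{remark}
By Remark \ref{rem:ricci}, equation \eqref{eq:short} says that the average of $\Phi_f$ at scale $\varepsilon$ behaves as a solution of the heat equation along the Ricci flow, evaluated at a random point of $M$. The right side of \eqref{eq:short} and the exponents determine the algebra spanned by the eigenfunctions, together with the operator $\Delta_g/\lambda$. So the fields determine the target up to scale. For the first eigenvalue the exponent in \eqref{eq:two} is $(N-1)/(N-2)$ on $S^{N-1}$, it is $2$ on $\mathbb{CP}^N$, and it is $2(N^2-1)/N^2$ on $SU(N)$.
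\end{remark}

\appendix

\section{Estimates for the Gaussian model}\label{app:gauss}

In this appendix we prove Lemmas \ref{lem:gauss} and \ref{lem:flux}. The decay estimates are standard, see \cite{GK80,Dim}, and we obtain them by the Combes--Thomas argument.

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
For $k\ge1$ put $\cD u=(\nabla u,\sigma_k^{-1}q_ku)$. The Poincar\'e inequality on blocks gives $\|u\|\le Ca_k\|\cD u\|$. On two adjacent blocks it gives the first bound in (a). If $\rho$ has Lipschitz constant $c/a_k$ with $c$ small, it follows that $\|(e^{\pm\rho}\cD e^{\mp\rho}-\cD)u\|\le\frac1{10}\|\cD u\|$. The conjugated form of $\cD^*\cD$ is therefore coercive, and the solution of $\cD^*\cD u=\cD^*\omega$ satisfies
\begin{equation}\label{eq:CT}
\|e^\rho\cD u\|+a_k^{-1}\|e^\rho u\|\le C\|e^\rho\omega\| .
\end{equation}
Taking $\omega=(0,\sigma_k^{-1}(\vp-\vp_x))$ gives the rest of (a). For $k=0$ part (a) is trivial.

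Put $\mathcal S\vp=(\nabla u,\sigma_k^{-1}(q_ku-\vp))$, or $\mathcal S=\nabla$ if $k=0$, so that $H_k=\frac12\|\mathcal S\vp\|^2$. Its kernel decays exponentially. The covariance of $\zeta$ is the inverse of $\cD_1^*\cD_1$, where $\cD_1\zeta=(\mathcal S\zeta,q\zeta)$, and $\|\zeta\|\le CL\|\cD_1\zeta\|$. So \eqref{eq:CT} holds for $\cD_1$, with $L$ in place of $a_k$. It also holds with Dirichlet conditions on any set of sites. In particular the kernel of $\vp'\mapsto\psi$ decays as claimed.

For the first part of (b) subtract a constant, so that $\vp'$ is supported in $b^*$ and $\|\vp'\|\le R^CN'_b$. Comparison with $\vp=0$ gives $\|\nabla\psi\|+\|\vp'-q\psi\|\le C\|\vp'\|$. The Euler--Lagrange equation is $\mathcal S^*\mathcal S\psi=q^*(\vp'-q\psi)$, and $\|q^*\|=1/L$. By (a) the symbol of $\mathcal S^*\mathcal S$ dominates a multiple of that of the lattice Laplacian. Hence $\|\nabla^2\psi\|\le C\|\vp'\|/L$. Now apply to $\omega=\nabla\psi$ the discrete Sobolev inequality
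\[
\sup|\omega|^2\le C\big(L^{-2}\|\omega\|^2+\log L\,\|\nabla\omega\|^2\big).
\]

For (c) let $\mathfrak c_k$ be the mean diagonal entry of $(\cD^*\cD)^{-1}$, and $\mathfrak c_0=0$. This is the mean conditional variance of the free field given the field of level $k$. The formula for the variance of $u_k[\zeta]$ is then the law of total variance. The operator $\cD^*\cD$ is bounded above by $\nabla^*\nabla+a_k^{-2}$. It is bounded below by the operator with Neumann conditions between the blocks. For both, Fourier analysis gives the value $\frac1{2\pi}\log a_k+O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Factor the law of $\psi+\zeta$ into the conditional laws of the three classes, each given $\vp'$ and the earlier classes. The conditional means and covariances are obtained by inverting $\cD_1^*\cD_1$ with Dirichlet conditions on the earlier classes. So they decay exponentially on the coarse scale, and the covariances lie between $c$ and $CL^2$. Let $m_\Delta$ be the conditional mean computed from the data truncated to distance $r$ from $\Delta$. Let $C_\Delta$ be the restriction of the conditional covariance to $\Delta$. Patches of one class are $r/8$ apart, so everything omitted is negligible. This proves (a).

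We continue modulo negligible, exponentially decaying kernels. Solving for the three classes in turn gives $\zeta=\mathcal W\eta$, where $\mathcal W$ is invertible, has range $Cr$, and satisfies $\mathcal W\mathcal W^*=(\cD_1^*\cD_1)^{-1}$. Hence $U=\cD_1\mathcal W$ is an isometry of range $Cr$. Put $\mathsf w=(\mathcal S\psi,q\psi-\vp')$. Then
\[
U^*\mathsf w=0,\qquad(\mathcal S\vp,\,q\vp-\vp')=\mathsf w+U\eta .
\]
Let $\theta_b$ act on each component of these vectors, and of $\eta$, by its mean over the corresponding bond, block or patch. By \eqref{eq:semigroup}, $h'_b=\frac12\langle\mathsf w,\theta_b\mathsf w\rangle$. So the left side of (c) minus the first two terms on its right side equals
\[
\tfrac12\langle\mathsf w+U\eta,\theta_b(\mathsf w+U\eta)\rangle-\tfrac12\langle\mathsf w,\theta_b\mathsf w\rangle-\tfrac12\langle\eta,\theta_b\eta\rangle
=\big\langle\mathsf w+\tfrac12U\eta,[\theta_b,U]\eta\big\rangle .
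\]
This is the sum over $b'$ of the antisymmetric expression
\[
\big\langle\mathsf w+\tfrac12U\eta,\big([\theta_b,U]\theta_{b'}-[\theta_{b'},U]\theta_b\big)\eta\big\rangle .
\]
The operator in it equals $\theta_bU\theta_{b'}-\theta_{b'}U\theta_b$, so it lives within distance $Cr$ of the supports of both functions. We define $J_{bb'}$ by evaluating the expression on the fields truncated to $b^+\cap b'^+$, and we put $J_{bb'}=0$ if $\mathrm{dist}(b,b')>2$. This gives (c).

Cut $U$ into blocks indexed by pairs of squares of side $r$. Each row and each column has a bounded number of nonzero blocks, of norm at most one. On each of them $\theta_b$ varies by at most $Cr/R$. Thus $\|[\theta_b,U]\|\le Cr/R$. By Lemma \ref{lem:gauss}(a) the norm of $\mathsf w+U\eta$ within distance $Cr$ of the support of $\theta_b$ is at most $C\cE_b^{1/2}$. The same then holds for $\eta=U^*(\mathsf w+U\eta)$ and for $\mathsf w$. This proves (b).
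\end{proof}

\section{The spectrum condition and rotation invariance}\label{app:rot}

Let $\mathbb P$ be a limit point as in Theorem \ref{thm:main}. Reflection positivity in $x_1$ gives a Hilbert space with a vacuum $\Omega$, on which translation by $x$, $x_1\ge0$, acts as $e^{-x_1H+ix_2P}$ with $H\ge0$, see \cite{GJ}.

We use the flat tube theorem \cite{JP} in the following form. Let a continuous function on $\R^2$ extend holomorphically in each variable $w_i$ to $|\operatorname{Im}w_i|<\pi/2$, the other variable being real, with a uniform bound. Then it extends holomorphically to $|\operatorname{Im}w_1|+|\operatorname{Im}w_2|<\pi/2$ with the same bound.

\begin{lemma}\label{lem:spectrum}
The spectrum condition $|P|\le H$ holds.
\end{lemma}

\begin{proof}
Let $A$ be a real continuous function of finitely many smeared fields supported in $|x|<\rho$, with $|A|\le1$. Let $\mathcal C_T(x)$ be the $\mathbb P_T$-expectation of the reflection of $A$ in $x_1=0$ times the translate of $A$ by $x$. It has three properties.

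(i) The Fourier coefficients of $\mathcal C_T(x_1,\cdot)$ are nonnegative and log-convex in $x_1\in[3\rho,T-3\rho]$. This is reflection positivity in $x_1$.

(ii) For real $x_1$, $\mathcal C_T$ extends holomorphically to $3\rho<\operatorname{Re}x_2<T-3\rho$, with $|\mathcal C_T|\le1$. Indeed, on the lattice it has the form $\operatorname{Tr}(\mathcal T^{m}\hat A_1\mathcal T^{m'}\hat A_2)/\int F_0$, with $m+m'$ fixed. Here $\mathcal T\ge0$ is the transfer operator over two rows in the direction $x_2$. The kernels $\hat A_i$ of the slabs containing the observables are dominated pointwise by a power of $\mathcal T$. For complex $m$ with integer real part, the Cauchy--Schwarz inequality for traces gives the bound $1$. The three lines theorem extends it to the strip. It passes to the limit by Montel's theorem.

(iii) Write $x=(a+a',a-a')$. There is $\rho_1$ such that, for $T$ large and $a'$ real, $\mathcal C_T$ extends holomorphically to $\rho_1<\operatorname{Re}a<T/4$, with $|\mathcal C_T|\le e^{CT^2}$. The same holds with $a$ and $a'$ exchanged.

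To prove (iii), slice the lattice torus along the lines $z_1+z_2=\mathrm{const}$. The transfer operator $\mathcal T$ for the step $(1,1)$ is positive, by reflection in the intermediate line. The torus closes after $T\Lambda/2$ steps, up to a unitary transverse shift which commutes with $\mathcal T$. Enclose the two observables in slabs of $m_0\Lambda$ steps each, with $m_0$ a fixed integer, and put $m_1=(T/2-2m_0)\Lambda$. For complex $a$, H\"older's inequality for Schatten norms bounds the trace by
\[
\|\mathcal T\|^{2m_0\Lambda}\operatorname{Tr}\mathcal T^{m_1}\le(\operatorname{Tr}\mathcal T^{m_1})^{T\Lambda/2m_1}.
\]
Now $\operatorname{Tr}\mathcal T^{m_1}$ is the partition function of the admissible torus with periods $(m_1,m_1)$ and $(T\Lambda,-T\Lambda)$. By Lemma \ref{lem:bounds}(a) the quotient of this bound by $\int F_0$ is at most $e^{CT^2}$. Montel's theorem gives (iii).

The bound in (iii) is not uniform in $T$, and we improve it with (i) and (ii). The map $a\mapsto\log\frac{a-\rho_1}{T/4-a}$ sends the disc with diameter $(\rho_1,T/4)$ onto the strip of half width $\pi/2$. Apply the flat tube theorem in these variables. Fix $0<v<v'<1$ and $x_1=T^{1/2}$. Since $\arctan v'<\pi/4$, for large $T$ the function $\mathcal C_T(x_1,\cdot)$ is holomorphic and bounded by $e^{CT^2}$ on the rectangle
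\[
|\operatorname{Re}x_2|\le4\rho,\qquad|\operatorname{Im}x_2|\le v'T^{1/2}.
\]
By (ii) it is bounded by $1$ on the long sides. Seen from $\pm ivT^{1/2}$, the short sides have harmonic measure at most $Ce^{-cT^{1/2}}$. Hence $|\mathcal C_T(T^{1/2},\pm ivT^{1/2})|\le2$ for large $T$.

The rectangle and the strips in (ii) cover a horizontal strip, so the Fourier series converges at these two points. By (i), $\mathcal C_T(x_1,i\sigma)$ is jointly log-convex in $(x_1,\sigma)$. It is at most $1$ at $(3\rho,0)$. Therefore
\[
|\mathcal C_T(x)|\le2\qquad\text{for}\quad3\rho\le x_1\le T^{1/2},\quad|\operatorname{Im}x_2|\le v(x_1-3\rho).
\]
This bound survives the limit $T\to\infty$. Letting $x_1\to\infty$, we see that the spectral measure of the vector defined by a translate of $A$ is supported in $v|P|\le H$. These vectors are total, and $v<1$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:rot}
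The measure $\mathbb P$ is invariant under rotations.
\end{proposition}

\begin{proof}
Let $S(x^1,\dots,x^m)=\E\prod_i\Phi_{f_i}(x^i)$, as a distribution. Let $t$ be continuous and supported in the unit disc, and let $\varepsilon\le1$. Multiplication by $\Phi_f(t^\varepsilon)$, combined with translation across a slab of width $2\varepsilon$, defines an operator of norm at most $C\log^\alpha(2/\varepsilon)$. This is the multiple reflection bound \cite[Section 10.5]{GJ}. Indeed, by Lemma \ref{lem:bounds}(b), a product of $m'$ such fields with disjoint supports has $L^2$ norm at most $(C\log^\alpha(2/\varepsilon))^{m'}$.

For complex arguments put
\[
\delta(x)=\min_i\big(\operatorname{Re}(x_1^{i+1}-x_1^i)-|\operatorname{Im}(x_2^{i+1}-x_2^i)|\big).
\]
Convolve $S$ in each variable with a function $t_i^\varepsilon$. For ordered arguments the result is a vacuum expectation of the above operators, separated by translation operators. By Lemma \ref{lem:spectrum} it extends holomorphically to $\delta(x)>2\varepsilon$, where it is bounded by $C\log^C(2/\varepsilon)$.

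The Dirac measure is a finite sum $\sum_\iota\partial^\iota t_\iota$, with $t_\iota$ continuous and supported in the unit disc. By scaling it also equals $\sum_\iota\varepsilon^{|\iota|}\partial^\iota(t_\iota^\varepsilon)$. Take $\varepsilon=\min(1,\delta(x)/4)$ and use Cauchy's estimates. We find that $S$ itself extends holomorphically to $\delta(x)>0$, with
\[
|S(x)|\le C\log^C(2+1/\delta(x)).
\]
The same holds for every ordering of the points, and with the two axes exchanged.

Call a real configuration generic if no two of its difference vectors are orthogonal and none is zero. After any rotation $\mathsf R_\vartheta$, a generic configuration has distinct first coordinates or distinct second coordinates. For the appropriate axis and ordering,
\[
\delta(\mathsf R_{\vartheta+i\sigma}x)=e^{-|\sigma|}\,\delta(\mathsf R_\vartheta x)>0 .
\]
Hence $\vartheta\mapsto S(\mathsf R_\vartheta x)$ extends to an entire periodic function bounded by $C(1+|\operatorname{Im}\vartheta|)^C$. Such a function is constant.

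So $S-S\circ\mathsf R_\vartheta$ is supported on a proper algebraic subset of $\R^{2m}$. Test it on a product of compactly supported functions, and decompose each of them with a smooth partition of unity of mesh $\varepsilon$. Only $O(\varepsilon^{1-2m})$ of the resulting products meet that subset. By \eqref{eq:logbound} each contributes at most $C\varepsilon^{2m}\log^C(2/\varepsilon)$. Letting $\varepsilon\to0$ gives $S=S\circ\mathsf R_\vartheta$. Since the moments determine $\mathbb P$, the claim follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} M.~Arnaudon and L.~Miclo, \emph{Means in complete manifolds: uniqueness and approximation}, ESAIM Probab. Stat. 18 (2014) 185.
\bibitem{BZ} E.~Br\'ezin and J.~Zinn-Justin, \emph{Spontaneous breakdown of continuous symmetries near two dimensions}, Phys. Rev. B 14 (1976) 3110.
\bibitem{BY} D.~Brydges and H.-T.~Yau, \emph{Grad $\phi$ perturbations of massless Gaussian fields}, Commun. Math. Phys. 129 (1990) 351.
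\bibitem{Car} M.~Carfora, \emph{Renormalization group and the Ricci flow}, Milan J. Math. 78 (2010) 319.
\bibitem{CDDR} M.~Carfora, C.~Dappiaggi, N.~Drago and P.~Rinaldi, \emph{Ricci flow from the renormalization of nonlinear Sigma models in the framework of Euclidean algebraic quantum field theory}, Commun. Math. Phys. 374 (2020) 241.
\bibitem{Dim} J.~Dimock, \emph{The renormalization group according to Balaban I, II}, arXiv:1108.1335, arXiv:1212.5562.
\bibitem{DST} W.~Dybalski, A.~Stottmeister and Y.~Tanimoto, \emph{The Ba{\l}aban variational problem in the non-linear sigma model}, arXiv:2403.09800.
\bibitem{Fri} D.~Friedan, \emph{Nonlinear models in $2+\epsilon$ dimensions}, Phys. Rev. Lett. 45 (1980) 1057; Ann. Phys. 163 (1985) 318.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity I}, Commun. Math. Phys. 62 (1978) 1.
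\bibitem{GK80} K.~Gaw\c edzki and A.~Kupiainen, \emph{A rigorous block spin approach to massless lattice theories}, Commun. Math. Phys. 77 (1980) 31.
\bibitem{GK86} K.~Gaw\c edzki and A.~Kupiainen, \emph{Continuum limit of the hierarchical $O(N)$ non-linear $\sigma$-model}, Commun. Math. Phys. 106 (1986) 533.
\bibitem{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum Physics}, 2nd ed., Springer (1987).
\bibitem{Gos} A.~Goswami, \emph{The variational problem and background field in the renormalization group method for non-linear sigma models}, arXiv:2204.08252.
\bibitem{Ham} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982) 255.
\bibitem{JP} M.~Jarnicki and P.~Pflug, \emph{Separately Analytic Functions}, EMS (2011).
\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Commun. Math. Phys. 103 (1986) 491.
\bibitem{OAI3} OpenAI, \emph{The canonical massive continuum limit of the two-dimensional $O(3)$ model}, preprint (2026), github.com/openai/math.
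\bibitem{OAI4} OpenAI, \emph{Sharp mass bounds for the two-dimensional $O(4)$ model}, preprint (2026), github.com/openai/math.
\bibitem{OS} K.~Osterwalder and R.~Schrader, \emph{Axioms for Euclidean Green's functions II}, Commun. Math. Phys. 42 (1975) 281.
\bibitem{Pol} A.~M.~Polyakov, \emph{Interaction of Goldstone particles in two dimensions}, Phys. Lett. B 59 (1975) 79.
\bibitem{Qiu} Z.~Qiu, \emph{Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$}, arXiv:2611.35889.
\bibitem{RR} G.~Rizi and S.~Rychkov, \emph{Analytical tensor RG studies for nonlinear sigma model in two dimensions: first steps}, arXiv:2612.09847.
\bibitem{Rot2} \emph{Rotational invariance of the $\Phi^4$ model on the plane}, arXiv:2612.26637.
\bibitem{Rot3} \emph{Universal rotational invariance of three-dimensional spin models}, arXiv:2612.26587.
\end{thebibliography}

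\end{document}
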